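\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathbb X}
\newcommand{\B}{\mathfrak B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\tc}{\tilde\chi}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Finite PBW bases for braided Hopf algebras of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a braided Hopf algebra, over any field, generated by a finite-dimensional triangular braided space of primitive elements. We show that Ufer's PBW basis of $R$ has finitely many generators if and only if $R$ has finite Gelfand--Kirillov dimension. We also show that a finitely generated pointed Hopf algebra of finite Gelfand--Kirillov dimension is Noetherian, and that this dimension is an integer, whenever its group of grouplikes is abelian or torsion-free.
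\end{abstract}

\maketitle

\section{Introduction}

Our subject is the relation between PBW bases and growth. A PBW basis consists of the ordered monomials in a set of generators, with each exponent bounded by the height of its generator. For an enveloping algebra all heights are infinite, so the growth is polynomial exactly when the set of generators is finite. For a braided Hopf algebra the heights may be finite, and counting no longer suffices. For instance, generators of height two and degrees $1,2,4,8,\dots$ would give the Hilbert series of a polynomial ring in one variable.

Kharchenko \cite{Kh} constructed PBW bases from Lyndon words for diagonal braidings. Ufer \cite{U1} extended this to every braided bialgebra quotient $T(V)/I$ of the tensor algebra of a finite-dimensional triangular braided vector space. His theorem gives no control over the number of PBW generators. Among its successors are the factorization theorem of Gra\~na and Heckenberger \cite{GH} and the PBW theorem of Zhou, Shen and Lu \cite{ZSL} for connected graded Hopf algebras in characteristic zero, where again all heights are infinite.

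Andruskiewitsch, Angiono and Heckenberger conjectured that a Nichols algebra of diagonal type and finite Gelfand--Kirillov dimension has finitely many PBW generators \cite{AAH1}. In characteristic zero they proved this in rank two \cite{AAH2}. Angiono and Garc\'ia Iglesias proved it in every rank \cite{AG}, using the classification of finite root systems and computer calculations. Many other quotients of diagonal type have been treated case by case, also in characteristic zero; see \cite{ACS,Ca} and the account in \cite{AHV}.

Our main result, Theorem \ref{main}, settles the matter under exactly the hypotheses of Ufer's theorem. \emph{For every field, every triangular braiding and every braided biideal $I$, the set of PBW generators is finite if and only if $T(V)/I$ has finite Gelfand--Kirillov dimension.} In that case the algebra is Noetherian and finitely presented, and its Gelfand--Kirillov dimension is the number of generators of infinite height. The proof uses no classification and no computer, and it does not use \cite{AG}. We also answer the question on the shape of the relations that Ufer poses after his main theorem.

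Brown and Gilmartin \cite{BG} asked whether every finitely generated Hopf algebra of finite Gelfand--Kirillov dimension is Noetherian. Andruskiewitsch, Heckenberger and Vendramin \cite{AHV} recently proved this for pointed Hopf algebras in characteristic zero under three assumptions: the diagram is finitely generated, the infinitesimal braiding is diagonal, and certain components of the Dynkin diagram do not occur. Theorem \ref{pointed} gives a positive answer, over any field and without these assumptions, for all pointed Hopf algebras with abelian coradical and all pointed Hopf domains. It does not cover arbitrary groups, for example finite nonabelian ones.

The central step concerns Nichols algebras of diagonal type. The determinant of the antipode yields a quadratic differential equation for the Hilbert series modulo a prime. If the growth were polynomial and the Weyl groupoid infinite, the Hilbert series would split into two factors lying in linearly disjoint fields, and the equation forbids this.

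Sections \ref{s:pre} and \ref{s:lyndon} contain preliminaries and a lemma on Lyndon words. The differential equation is derived in Section \ref{s:hilbert} and applied in Section \ref{s:nichols}. Section \ref{s:noeth} passes from Nichols algebras to arbitrary relations. The main theorem is proved in Section \ref{s:main} and applied to pointed Hopf algebras in Section \ref{s:pointed}. Section \ref{s:ex} gives two examples marking the limits of the result. The ground field $k$ is arbitrary, and Noetherian means left and right Noetherian.

\section{Braided bialgebras and their growth}\label{s:pre}

We first recall Ufer's theorem, keeping the conventions of \cite{U1}. Let $(V,c)$ be a braided vector space with a finite totally ordered basis $X$. It is \emph{left triangular} if
\[
c(x\otimes y)\in\gamma_{x,y}\,y\otimes x+\sum_{z>y}z\otimes V\qquad(x,y\in X)
\]
for some scalars $\gamma_{x,y}$, which are then nonzero. We extend $\gamma$ bimultiplicatively to the set $\X$ of words in $X$. The tensor algebra $T=T(V)=k\X$ is a braided Hopf algebra in which $V$ is primitive. A \emph{braided biideal} is an ideal and coideal $I$ such that $c$ maps $I\otimes T+T\otimes I$ onto itself.

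Words are ordered lexicographically, a proper prefix being smaller than the word. The length of $u$ is $l(u)$. A nonempty word is \emph{Lyndon} if it is smaller than all its nonempty proper suffixes. Every word is uniquely a nonincreasing product of Lyndon words, its \emph{Lyndon letters}, and the last of these is its smallest nonempty suffix. If $u=u'u''$ is Lyndon and $u''$ is its smallest nonempty proper suffix, then $u'<u''$ are both Lyndon; this is the \emph{Shirshov decomposition}. See \cite[Chapter 5]{Lo}.

\begin{defn}
A word $u$ is \emph{normal} if it is not congruent modulo $I$ to a linear combination of shorter words and larger words of the same length. Let $S_I$ be the set of normal Lyndon words. The \emph{height} $h(u)\in\{2,3,\dots,\infty\}$ of $u\in S_I$ is the least $e$ such that $u^e$ is not normal. Put
\begin{gather*}
B_I=\{u_1^{e_1}\cdots u_r^{e_r}: r\ge0,\ u_1>\dots>u_r\text{ in }S_I,\ 0<e_i<h(u_i)\},\\
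m(n)=\#\{u\in S_I:l(u)\le n\}.
\end{gather*}
\end{defn}

Factors of normal words are normal. The normal words of length at most $n$ form a basis of the image of $\bigoplus_{i\le n}V^{\otimes i}$ in $T/I$.

\begin{thm}[{Ufer \cite[Section 6]{U1}}]\label{ufer}
Let $V$ be left triangular and $I$ a braided biideal. Then $B_I$ is a basis of $T/I$, and hence is the set of all normal words. If $h(u)<\infty$, then $\gamma_{u,u}$ is a root of unity.
\end{thm}

\begin{lem}\label{count}
If $\GK T/I=d<\infty$, then $m(n)=O(\log n)$ and at most $d$ elements of $S_I$ have infinite height. If $S_I$ is finite, then $\GK T/I$ is the number of its elements of infinite height.
\end{lem}

\begin{proof}
The set $B_I$ contains at least $2^{m(n)}$ words of length at most $n\,m(n)$. Thus $2^{m(n)}=O((n\,m(n))^{d+1})$, which gives $m(n)=O(\log n)$. The other claims follow by counting the words in $B_I$.
\end{proof}

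We use the following standard facts.
\begin{itemize}
\item[(N1)] Consider an exhaustive ascending $\N_0$-filtration of an algebra $A$, or a filtration of an $\N_0$-graded algebra $A$ by graded subspaces which is finite in each degree. Then $\GK\gr A\le\GK A$, and $A$ is Noetherian if $\gr A$ is.
\item[(N2)] Let $A$ be connected graded and $z$ homogeneous of positive degree with $zA=Az$. If $A/(z)$ is Noetherian, so is $A$ \cite[Lemma 8.2]{ATV}.
\item[(N3)] A connected graded Noetherian algebra is finitely presented, because the terms of the minimal free resolution of $k$ are finitely generated.
\end{itemize}

The next lemma is a version of an argument of Rosso \cite{Ro}.

\begin{lem}\label{prim}
Let $R$ be a Hopf algebra in the category of Yetter--Drinfeld modules over a group. Let $z_1,\dots,z_n$ be linearly independent primitive elements, homogeneous for the coaction. Then the $2^n$ products $z_{i_1}\cdots z_{i_r}$ with $i_1<\dots<i_r$ are linearly independent.
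\end{lem}

\begin{proof}
Let $P$ be the space of primitive elements. We first work in the Nichols algebra $\B(P)$. Choose a functional $f$ on $\B(P)$, supported in degree one, with $f(z_i)=\delta_{in}$. If $a,b$ are polynomials in $z_1,\dots,z_{n-1}$, then $(\id\otimes f)\Delta(a+bz_n)=b$. Independence in $\B(P)$ follows by induction on $n$.

Now take a relation in $R$ whose longest products have $r$ factors. The reduced iterated coproduct with values in $R^{\otimes r}$ kills the shorter products and acts on the longest ones as the quantum symmetrizer. So the longest products satisfy a relation in $\B(P)$, which is impossible.
\end{proof}

\section{Lyndon words in Noetherian algebras}\label{s:lyndon}

Together with Lemma \ref{count}, the following lemma reduces the finiteness of $S_I$ to the Noetherian property. Ascending chains are used for a similar purpose, for Nichols algebras, in \cite{AHV}.

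\begin{lem}\label{linear}
Suppose that $I$ is graded by length, $T/I$ is right Noetherian, and $S_I$ is infinite. Then there is $C>0$ with $m(n)\ge n/C$ for all $n$.
\end{lem}

\begin{proof}
For $u\in S_I$, the words $\ge u$ span a right ideal $J_u$ of $T/I$. If $u'<u$ in $S_I$, then $u'\notin J_u$, since $u'$ is normal and $I$ is graded. Hence $J_u\subsetneq J_{u'}$, and so $S_I$ is well-ordered.

Let $Y$ be the set of those $u\in S_I$ which are exceeded by only finitely many elements of $S_I$. If $Y$ is nonempty it has a least element, so it is finite. Let $C\ge1$ bound the lengths of its elements. The set $S_I\setminus Y$ is nonempty and has no largest element.

Given $u\in S_I\setminus Y$, choose a shortest $u'\in S_I\setminus Y$ with $u'\ge u$. Write $u'=xv_1\cdots v_r$ with $x\in X$ and Lyndon words $v_1\ge\dots\ge v_r$. Each $v_i$ is normal, is shorter than $u'$, and satisfies $v_i\ge v_r>u'$. Therefore $v_i\in Y$. Repeated Shirshov decomposition shows that $xv_1\cdots v_j\in S_I$ for $0\le j\le r$. Thus $m(n)\ge n/C$ for $n\le l(u')$. The words $u'$ are cofinal in $S_I\setminus Y$, so there are infinitely many of them and their lengths are unbounded.
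\end{proof}

\section{The antipode and the Hilbert series}\label{s:hilbert}

This section provides two tools for diagonal braidings. Let $\alpha_1,\dots,\alpha_\theta$ be the standard basis of $\Z^\theta$, and let $\sigma(\mu)$ be the sum of the coordinates of $\mu$. For a bicharacter $\chi:\Z^\theta\times\Z^\theta\to k^\times$ put
\[
q(\mu)=\chi(\mu,\mu),\qquad \tc(\mu,\nu)=\chi(\mu,\nu)\chi(\nu,\mu),\qquad Q(\mu)=q(\mu)\prod_i q(\alpha_i)^{-\mu_i}.
\]
Then $Q(\alpha_i)=1$ and $Q(\mu+\nu)=Q(\mu)Q(\nu)\tc(\mu,\nu)$. In particular $Q$ takes values in the finitely generated group $\Omega$ generated by the values of $\tc$.

\begin{defn}
Let $V$ have a basis $x_1,\dots,x_\theta$ with $\deg x_i=\alpha_i$ and $c(x_i\otimes x_j)=\chi(\alpha_i,\alpha_j)x_j\otimes x_i$. A \emph{diagonal algebra} of rank $\theta$ is a quotient $R$ of $T(V)$ by a $\Z^\theta$-graded biideal contained in $\bigoplus_{n\ge2}V^{\otimes n}$. Its Hilbert series is $\cH=\sum_\mu d_\mu t^\mu$, where $d_\mu=\dim R_\mu$.
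\end{defn}

The Nichols algebra $\B(V)$ is a quotient of every diagonal algebra on $V$. It is the only one without nonzero primitive elements of degree at least two.

\begin{lem}\label{det}
For every diagonal algebra and every $\lambda\in\N_0^\theta$,
\[
\prod_{\mu+\nu=\lambda}Q(\mu)^{d_\mu d_\nu}=\prod_{\mu+\nu=\lambda}\tc(\mu,\nu)^{d_\mu d_\nu}.
\]
\end{lem}

\begin{proof}
On $(R\otimes R)_\lambda$ consider the operators
\[
f(x\otimes y)=x_{(1)}\otimes x_{(2)}y,\qquad g(x\otimes y)=xy_{(1)}\otimes y_{(2)}.
\]
They are unipotent, since $f-\id$ lowers and $g-\id$ raises the degree of the first factor. If $\cS$ is the antipode and $x,y$ are homogeneous, then
\begin{align*}
g(\cS\otimes\id)f(x\otimes y)
&=\chi(\deg x_{(3)},\deg y_{(1)})\,\cS(x_{(1)})x_{(2)}y_{(1)}\otimes x_{(3)}y_{(2)}\\
&=\chi(\deg x,\deg y_{(1)})\,y_{(1)}\otimes xy_{(2)}.
\end{align*}
This is $c(x\otimes y)$ plus terms whose first factor has smaller degree than $y$. So $g(\cS\otimes\id)fc^{-1}$ is unipotent, and $\det(\cS\otimes\id)=\det c$.

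Now square this equation. On $R_\mu\otimes R_\nu$ the map $c^2$ is the scalar $\tc(\mu,\nu)$. On $R_\mu$ the map $\cS^2$ is the scalar $Q(\mu)$, because $\cS^2(x_i)=x_i$ and $\cS^2(xy)=\tc(\deg x,\deg y)\cS^2(x)\cS^2(y)$.
\end{proof}

Let $\F$ be a finite prime field, unrelated to $k$, and let $\phi:\Omega\to(\F,+)$ be a homomorphism. Then $b=\phi\circ\tc$ is a symmetric bilinear form, which we extend to vectors with entries in any commutative $\F$-algebra. On $\F[[t]]=\F[[t_1,\dots,t_\theta]]$ define operators termwise by
\[
\nabla t^\mu=\mu\,t^\mu,\qquad \partial t^\mu=\phi(Q(\mu))\,t^\mu.
\]
The first is a vector-valued derivation. The second satisfies
\begin{equation}\label{leibniz}
\partial(fg)=f\,\partial g+g\,\partial f+b(\nabla f,\nabla g).
\end{equation}
Applying $\phi$ to Lemma \ref{det} gives
\begin{equation}\label{peterson}
\cH\,\partial\cH=b(\nabla\cH,\nabla\cH)\qquad\text{in }\F[[t]].
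\end{equation}

\begin{rem}
Equation \eqref{peterson} is an analogue of Peterson's recursion for root multiplicities \cite[Chapter 11]{Kac}. The operator identity behind it is modelled on the identities for multiplicative unitaries in \cite{BS}.
\end{rem}

Next let $\ell:\mathbb R^\theta\to\mathbb R$ be a nonzero linear form. Let $\cA_0\subset\F[[t]]$ consist of the series on whose support $\ell$ is bounded. Let $\cA_1$ consist of those on whose support $\ell-\sigma/2$ is bounded below. Both are rings containing $\F[t]$. Denote their fields of fractions by $K_0$ and $K_1$, and put $K=\F(t)$. The proof below uses an auxiliary polynomial, as in Diophantine approximation.

\begin{lem}\label{disjoint}
The fields $K_0$ and $K_1$ are linearly disjoint over $K$.
\end{lem}

\begin{proof}
Let $g_1,\dots,g_r\in\cA_0$ be linearly independent over $\F[t]$, and suppose $\sum f_ig_i=0$ with $f_i\in\cA_1$. It suffices to show that all $f_i$ vanish. Choose $C$ with $|\ell|\le C$ on the supports of the $g_i$.

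Let $s$ be large and $L=s^{1-1/(2\theta)}$. If $P$ is a polynomial of degree at most $L$, every monomial $t^\mu$ of $Pf_i$ with $\ell(\mu)\le s+C$ has $\sigma(\mu)=O(s)$, uniformly in $P$. There are only $O(s^{\theta-1})$ exponents of this size with $|\ell(\mu)-s|\le C$. On the other hand, the polynomials $P$ form a space of dimension at least $s^{\theta-1/2}/\theta!$. So we can choose $P\ne0$ such that no $Pf_i$ has a monomial with $|\ell(\mu)-s|\le C$.

Write $Pf_i=p_i+p_i'$, where $p_i$ is supported in $\ell<s-C$ and $p_i'$ in $\ell>s+C$. Each $p_i$ is a polynomial. The series $\sum p_ig_i$ is supported in $\ell<s$, and its negative $\sum p_i'g_i$ is supported in $\ell>s$. Both therefore vanish, and so all $p_i$ vanish. But if $f_i\ne0$, then $Pf_i$ has a monomial of degree at most $L+O(1)=o(s)$. For large $s$ this monomial belongs to $p_i$, a contradiction.
\end{proof}

\section{Nichols algebras of diagonal type}\label{s:nichols}

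We recall what we need about Heckenberger's Weyl groupoid \cite{He}. For an ordered basis $E=(e_1,\dots,e_\theta)$ of $\Z^\theta$, let $\B(E)$ be the Nichols algebra with generators of degrees $e_i$ and braiding given by $\chi$. Its Hilbert series has a unique expansion
\[
\prod_{0\ne\beta\in\N_0E}(1-t^\beta)^{-a^E(\beta)},\qquad a^E(\beta)\in\Z.
\]
Extend $a^E$ to an even function on $\Z^\theta$, with value zero where it is not yet defined. The \emph{labels} of $E$ are the scalars $q(e_i)$ and $\tc(e_i,e_j)$. The \emph{graph} of $E$ has vertices $e_i$, and distinct vertices $e_i,e_j$ are adjacent if $\tc(e_i,e_j)\ne1$. For $i\ne j$ put
\[
m_{ij}=\inf\bigl\{n\ge0:\ (1+q(e_i)+\dots+q(e_i)^n)\bigl(1-q(e_i)^n\tc(e_i,e_j)\bigr)=0\bigr\}.
\]
Thus $m_{ij}>0$ exactly for adjacent vertices. If $m_{ij}<\infty$ for all $j\ne i$, the \emph{reflection} $\rho_iE$ is obtained by replacing $e_i$ with $-e_i$ and each other $e_j$ with $e_j+m_{ij}e_i$. For this $i$, the bases $E$ and $\rho_iE$ have the same numbers $m_{ij}$, so $\rho_i^2E=E$. Let $\cE$ be the set of bases obtained from $E_0=(\alpha_1,\dots,\alpha_\theta)$ by iterated reflections.

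The following facts hold over any field.
\begin{itemize}
\item[(R1)] In the coordinates given by $E$, the function $a^E$ depends only on the labels. We have $a^E(e_i)=1$, and $a^E(Ne_i)\ne0$ for at most one $N\ge2$. Also $a^E(e_j+ne_i)=1$ for all integers $0\le n\le m_{ij}$. These statements express twist invariance and the description of the components of degree $ne_i$ and $e_j+ne_i$; see \cite[Section 3]{AS} and \cite[Section 2]{HY}.
\item[(R2)] If $\rho_iE$ is defined, then $a^{\rho_iE}=a^E$. Indeed, by the reflection theorem \cite[Theorem 1 and Section 3]{AHS}, there is a $\Z^\theta$-graded space $\mathcal K$ with graded isomorphisms $\B(E)\cong\mathcal K\otimes\B(kx_i)$ and $\B(\rho_iE)\cong\mathcal K\otimes\B(kx_i^*)$, where $\deg x_i^*=-e_i$.
\item[(R3)] If all iterated reflections are defined and $\cE$ is finite, then $\B(E_0)$ is Noetherian. Indeed, it is generated by homogeneous root vectors $y_1,\dots,y_N$ such that the braided commutator of $y_i$ and $y_j$, for $i<j$, is a polynomial in $y_{i+1},\dots,y_{j-1}$ \cite[Sections 2 and 4]{HY}. Now adjoin these one at a time and apply \cite[1.2.10]{MR}.
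\end{itemize}

In characteristic zero the next statement is the theorem of \cite{AG}.

\begin{thm}\label{nichols}
If $\GK\B(E_0)<\infty$, then all iterated reflections are defined and $\cE$ is finite.
\end{thm}

\begin{proof}
Reflections in different components of the graph do not interact, and each component generates a Nichols subalgebra. So we may assume that the graph of $E_0$ is connected. Put $a=a^{E_0}$, let $\Phi$ be its support, and let $\Phi_+=\Phi\cap\N_0^\theta$. Members of bases in $\cE$ are called \emph{real roots}. They lie in $\Phi$ by (R1) and (R2).

\smallskip\noindent\emph{Step 1: a symmetry of infinite order.}
By Theorem \ref{ufer}, every element of $\Phi_+$ is of the form $\deg u$ or $h(u)\deg u$ with $u\in S_I$, where $\B(E_0)=T/I$. Lemma \ref{count} gives
\begin{equation}\label{sparse}
\#\{\beta\in\Phi:\|\beta\|\le n\}=O(\log n).
\end{equation}
It also shows that $q(\beta)$ is a root of unity for all but finitely many $\beta\in\Phi$. The values of $\chi$ generate a finitely generated group, so $q(\Phi)$ is finite.

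By (R1), (R2) and \eqref{sparse}, all $m_{ij}$ are finite at every $E\in\cE$. For adjacent vertices we have $e_i+e_j\in\Phi$ and $\tc(e_i,e_j)=q(e_i+e_j)/(q(e_i)q(e_j))$. Hence only finitely many labels occur in $\cE$.

An automorphism of $\Z^\theta$ preserving $q$ commutes with the operations $\rho_i$. Therefore
\[
W=\{w\in GL_\theta(\Z): q\circ w=q,\ wE_0\in\cE\}
\]
is a group acting on $\cE$, and bases with the same labels lie in the same orbit. It preserves $a$ by (R1) and (R2).

Suppose from now on that $\cE$ is infinite. Then $\theta\ge2$ and $W$ is infinite. Since $GL_\theta(\Z)$ is virtually torsion-free, $W$ contains an element $w$ of infinite order. Call a vector \emph{moving} if its orbit under $w$ is infinite. The other vectors form a proper rational subspace.

\smallskip\noindent\emph{Step 2: the moving real roots generate $\Z^\theta$.}
Let $M$ be the subgroup they generate. We show by induction on $r$ that a vertex of any $E\in\cE$ at distance $r$ from the moving vertices of $E$ lies in $M$. This suffices, since $E_0$ is connected and has a moving vertex.

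The case $r=0$ is clear. Otherwise let $e_{i_0},\dots,e_{i_r}$ be a shortest path from a moving vertex to the given one. The vertex $e'=e_{i_1}+m_{i_0i_1}e_{i_0}$ of $\rho_{i_0}E$ is moving. If $r=1$, this shows $e_{i_1}\in M$. If $r>1$, none of $e_{i_2},\dots,e_{i_r}$ is adjacent to $e_{i_0}$. So $e',e_{i_2},\dots,e_{i_r}$ is a path in $\rho_{i_0}E$, and induction applies.

\smallskip\noindent\emph{Step 3: splitting the Hilbert series.}
An infinite $w$-orbit contains at least $(1+o(1))\log n/\log\|w\|$ vectors of norm at most $n$. By \eqref{sparse}, $\Phi$ contains only finitely many infinite orbits.

Let $\pi$ be the spectral projection of $w$ on $\mathbb R^\theta$ belonging to the eigenvalues of modulus greater than one, and put $\ell=\sigma\circ\pi$. Then $\ell$ vanishes on vectors that are not moving. Let $\beta\in\Phi$ be moving. As $n\to+\infty$ we have $w^n(1-\pi)\beta=O(n^\theta)$, so \eqref{sparse} forces $\pi\beta\ne0$. The coordinates of $w^n\beta$ all have the same sign, so $|\sigma(w^n\beta)|$ grows exponentially. Consequently
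\begin{equation}\label{limits}
\frac{\ell(w^n\beta)}{\sigma(w^n\beta)}\to1,\qquad \ell(w^{-n}\beta)\to0\ \text{exponentially}\qquad(n\to+\infty).
\end{equation}
In particular $\ell\ne0$. Define
\[
\Psi_1=\{\beta\in\Phi_+:\ell(\beta)\ge\sigma(\beta)/2\},\qquad \Psi_0=\Phi_+\setminus\Psi_1.
\]
Since $a$ is constant on orbits, \eqref{limits} gives
\begin{equation}\label{summable}
\sum_{\beta\in\Psi_0}|a(\beta)\ell(\beta)|<\infty.
\end{equation}

The graph has an edge, so $\Omega\ne1$. Choose a nonzero homomorphism $\phi$ from $\Omega$ to some finite prime field $\F$, and use the notation of Section \ref{s:hilbert}. Then $b\ne0$. In $\F[[t]]$ write
\[
\cH=\cH_0\cH_1,\qquad \cH_\epsilon=\prod_{\beta\in\Psi_\epsilon}(1-t^\beta)^{-a(\beta)}.
\]
Clearly $\cH_1\in\cA_1$. By \eqref{summable}, $\cH_0$ is a quotient of two elements of $\cA_0$. The rings $\cA_\epsilon$ are stable under $\partial$ and the components of $\nabla$. By the product rules, it follows that
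\[
F_\epsilon=\frac{\nabla\cH_\epsilon}{\cH_\epsilon}=\sum_{\beta\in\Psi_\epsilon}\sum_{j\ge1}a(\beta)\,\beta\,t^{j\beta}\in K_\epsilon^\theta,
\qquad
G_\epsilon=\frac{\partial\cH_\epsilon}{\cH_\epsilon}-b(F_\epsilon,F_\epsilon)\in K_\epsilon.
\]
Dividing \eqref{peterson} by $\cH^2$ and using \eqref{leibniz}, we obtain
\begin{equation}\label{split}
b(F_1,F_0)=G_0+G_1.
\end{equation}

\smallskip\noindent\emph{Step 4: if $p\in K^\theta$ and $p\cdot F_\epsilon\in K$, then $p\cdot\beta=0$ for all but finitely many real roots $\beta\in\Psi_\epsilon$.}
Here the dot is the standard scalar product. Clearing denominators, we may assume that $p=\sum_\nu p_\nu t^\nu$ and $p\cdot F_\epsilon$ are polynomials of degree at most $d$. Let $\beta\in\Psi_\epsilon$ be a real root with $\sigma(\beta)>d$. Call $j\ge1$ \emph{bad} if
\[
j\beta+\nu=j'\gamma+\nu'
\]
for some $j'\ge1$, some $\gamma\in\Phi_+$ not proportional to $\beta$, and some $\nu,\nu'\in\N_0^\theta$ with $\sigma(\nu),\sigma(\nu')\le d$. Each triple $(\gamma,\nu,\nu')$ accounts for at most one $j$, and $\sigma(\gamma)\le j\sigma(\beta)+d$. By \eqref{sparse}, only $O(\log n)$ numbers $j\le n$ are bad.

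By (R1), we can therefore choose $j$ which is not bad and for which the coefficient of $t^{j\beta}$ in $F_\epsilon$ is $\beta$. Let $\sigma(\nu)\le d$. Since $\beta$ is indivisible and $\sigma(\beta)>d$, the coefficient of $t^{j\beta+\nu}$ in $p\cdot F_\epsilon$ is exactly $p_\nu\cdot\beta$. It vanishes because $\sigma(j\beta+\nu)>d$. Thus $p\cdot\beta=0$.

\smallskip\noindent\emph{Step 5: the contradiction.}
Let $\beta,\gamma$ be moving real roots. We may replace each of them by plus or minus its image under a power of $w$ that acts trivially on $\F^\theta$; this changes $b(\beta,\gamma)$ at most by a sign. By \eqref{limits}, infinitely many such replacements of $\gamma$ lie in $\Psi_0$, and infinitely many of $\beta$ lie in $\Psi_1$.

By Step 4, applied to a basis of the space $\{p\in K^\theta:p\cdot F_0\in K\}$, we may thus assume that this space is orthogonal to $\gamma$. Then there is a $K$-linear map $\psi:K_0\to K$ with $\psi(1)=0$ and $\psi(F_0)=\gamma$ componentwise. By Lemma \ref{disjoint}, equation \eqref{split} holds in $K_1\otimes_KK_0$. Applying $\id\otimes\psi$ gives
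\[
b(F_1,\gamma)=\psi(G_0)\in K.
\]
A second application of Step 4 gives $b(\beta,\gamma)=0$. By Step 2 we conclude that $b=0$, a contradiction.
\end{proof}

We also need a bound on the graphs that can occur. Call $\mu,\nu\in\Z^\theta$ \emph{twins} if $q(\mu)=q(\nu)$ and $\tc(\mu,\cdot)=\tc(\nu,\cdot)$. This relation is preserved by negation and by adding a common vector. For twins we have $\tc(\mu,\nu)=q(\mu)^2$.

\begin{lem}\label{star}
If $\GK\B(E_0)<\infty$, then no vertex of $E_0$ is adjacent to four vertices that are twins of each other.
\end{lem}

\begin{proof}
By Theorem \ref{nichols}, all reflections are defined and $\cE$ is finite. We first show that three twins $e_1,e_2,e_3$ in any $E\in\cE$ are pairwise nonadjacent. Otherwise $\zeta=q(e_1)$ satisfies $\zeta^2\ne1$. As $m_{12}$ is finite, $\zeta$ has finite order $N\ge3$, and $m_{ij}=N-2$ for distinct $i,j\le3$. On the span of these vertices, $q(\sum n_ie_i)=\zeta^{(\sum n_i)^2}$. Hence $\rho_1,\rho_2,\rho_3$ preserve their labels. These reflections therefore realize the Weyl group of the $3\times3$ Cartan matrix with all off-diagonal entries $2-N$. That group is infinite, a contradiction.

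Now let $x$ be adjacent to twins $z_1,\dots,z_4$. Reflection at $x$ produces twins $z_j'=z_j+nx$, with a common $n\ge1$, all adjacent to $-x$. They are pairwise nonadjacent. Reflecting at each of them in turn therefore gives the twins $-z_j'$, all adjacent to $x'=-x+n'\sum z_j'$, where $n'\ge1$. We can repeat this process indefinitely. The resulting vectors
\[
v_0=-\tfrac12\textstyle\sum z_j,\quad v_1=x,\quad v_2=\tfrac12\sum z_j',\quad v_3=x',\quad\dots
\]
satisfy $v_{i+1}=c_iv_i-v_{i-1}$ with $c_i\ge2$. Their $x$-coordinates increase strictly, which contradicts the finiteness of $\cE$.
\end{proof}

\section{The Noetherian property}\label{s:noeth}

We now allow arbitrary relations. Turning a primitive element into a new generator by means of a filtration is a familiar device, used for instance in \cite{AAH1,ACS}. Here we apply it repeatedly to minimal counterexamples.

\begin{thm}\label{diag}
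Every diagonal algebra of finite Gelfand--Kirillov dimension is Noetherian.
\end{thm}

\begin{proof}
Let $R$ be a counterexample of rank $\theta$, with $\GK R\le d$. Consider the $\Z^\theta$-graded biideals $J\subset R$ in degrees at least two for which $R/J$ is not Noetherian. They are closed under unions of chains, since by (N3) a union with Noetherian quotient would be a finitely generated ideal. By Zorn's lemma we may assume that the quotient of $R$ by any nonzero graded biideal in degrees at least two is Noetherian.

By Theorem \ref{nichols} and (R3), $R$ is not a Nichols algebra. So it contains a primitive element $z\ne0$ of some degree $\mu$ with $\sigma(\mu)\ge2$. We claim that $z$ can be chosen with $\tc(\mu,\cdot)\ne1$.

Suppose not. Then for every such $z$ the elements $x_iz-\chi(\alpha_i,\mu)zx_i$ are again primitive. They cannot all vanish: otherwise $zR=Rz$, and $R$ would be Noetherian by (N2). So $R$ has a nonzero homogeneous primitive element in every sufficiently large total degree. Lemma \ref{prim} then gives $2^n$ independent elements of degree $O(n^2)$, which is impossible. This proves the claim.

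For such a $z$ let $J=(z)$ and $R'=\bigoplus_nJ^n/J^{n+1}$. This is a $\Z^\theta\times\Z$-graded braided Hopf algebra. It is generated by the nonzero primitive elements $\bar x_i$ and $\bar z$, whose degrees $(\alpha_i,0)$ and $(\mu,1)$ form a basis of the grading group. So $R'$ is a diagonal algebra of rank $\theta+1$, with bicharacter pulled back from $\Z^\theta$. By (N1) it is not Noetherian and $\GK R'\le d$.

Iterating the whole construction gives new generators $z_1,z_2,\dots$, whose degrees project to vectors $\mu_n\in\Z^\theta$ with $\tc(\mu_n,\cdot)\ne1$. For every $N$, the Nichols algebra on $x_1<\dots<x_\theta<z_1<\dots<z_N$ has Gelfand--Kirillov dimension at most $d$. Its normal Lyndon words include all $z_n$, and all $x_iz_n$ with $\tc(\alpha_i,\mu_n)\ne1$. By Theorem \ref{ufer} and Lemma \ref{count}, at most $d$ of the corresponding scalars $q(\mu_n)$ and $q(\alpha_i+\mu_n)$ are not roots of unity. All of them lie in one finitely generated group. Hence the tuples
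\[
\bigl(q(\mu_n),\tc(\alpha_1,\mu_n),\dots,\tc(\alpha_\theta,\mu_n)\bigr),\qquad n\ge1,
\]
take only finitely many values. Four generators with the same tuple are twins adjacent to some $\alpha_i$. This contradicts Lemma \ref{star}.
\end{proof}

The \emph{FC-centre} of a group is the subgroup of elements with finitely many conjugates. It is abelian if the group is abelian or torsion-free \cite[Lemma 4.1.6]{Pa}.

\begin{prop}\label{degen}
Let $k$ be algebraically closed, and let $A$ be a finitely generated pointed Hopf algebra with $\GK A<\infty$. If $G=G(A)$ has abelian FC-centre, then $A$ is Noetherian.
\end{prop}

\begin{proof}
Choose a finite-dimensional subcoalgebra $C\ni1$ generating $A$ as an algebra, with coradical filtration $(C_i)$. The spaces
\[
A_{(n)}=\sum_{i_1+\dots+i_r\le n}C_{i_1}\cdots C_{i_r}
\]
form a bialgebra filtration. Hence $A_{(0)}=kG$, and $G$ is generated by $G(C)$. By Gromov's theorem \cite{Gr}, $G$ is virtually nilpotent. The associated graded Hopf algebra is finitely generated. It is a bosonization $R\#kG$, where $R$ is a connected graded Hopf algebra in Yetter--Drinfeld modules over $G$.

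Let $R'=\bigoplus_n(R^+)^n/(R^+)^{n+1}$. It is generated by the space $V=R^+/(R^+)^2$ of primitive elements, which is a finitely generated $kG$-module. By (N1), $\GK R'\#kG<\infty$.

We claim that $V$ is finite-dimensional. Take finitely many module generators of $V$, homogeneous for the coaction, and consider the span of their translates by group elements of word length at most $n$. If $\dim V=\infty$, these spans increase strictly with $n$. So we find independent homogeneous elements $z_1,z_2,\ldots\in V$ such that $z_n$ is a word of length at most $2n+1$ in fixed generators of $R'\#kG$. Lemma \ref{prim} then contradicts polynomial growth.

The support of $V$ is thus finite and stable under conjugation, so it generates an abelian subgroup $\Gamma$. Regard $R'$ as a Hopf algebra in Yetter--Drinfeld modules over $\Gamma$. Choose a basis $v_1,\dots,v_\theta$ of $V$, homogeneous for the coaction and for the grading inherited from $R$, such that
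\[
g\cdot v_i\in k^\times v_i+\sum_{j<i}kv_j\qquad(g\in\Gamma).
\]
Order $\N_0^\theta$ lexicographically, reading from the last coordinate. Filter each homogeneous component of $R'$ by the spans of the words in the $v_i$ of multidegree at most $\mu$. This filtration is compatible with the product, the coproduct and the Yetter--Drinfeld structure. Its associated graded object is a diagonal algebra $D$ of finite Gelfand--Kirillov dimension.

By Theorem \ref{diag}, $D$ is Noetherian. By (N1), so are $R'$ and $R$. Since $G$ is polycyclic-by-finite, $R\#kG$ is Noetherian \cite[1.5.12]{MR}, and hence so is $A$.
\end{proof}

\section{A finite PBW basis for triangular braidings}\label{s:main}

We return to the setting of Section \ref{s:pre} and state the main theorem.

\begin{thm}\label{main}
Let $(V,c)$ be a finite-dimensional left triangular braided vector space over any field, let $I\subsetneq T(V)$ be a braided biideal, and let $R=T(V)/I$. Then the set $S_I$ of PBW generators is finite if and only if $\GK R<\infty$. In that case:
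\begin{enumerate}
\item $\GK R=\#\{u\in S_I:h(u)=\infty\}$;
\item $R$ is Noetherian;
\item $I$ has a finite Gr\"obner basis, each of whose leading words is a letter, a product $uv$ with $u<v$ in $S_I$, or a power $u^{h(u)}$ with $u\in S_I$.
\end{enumerate}
\end{thm}

\begin{rem}
A braiding $c$ is right triangular when $\tau c\tau$ is left triangular, where $\tau$ is the flip. By \cite[Section 7]{U1}, reversing words exchanges the braided biideals for these two braidings. So the theorem also holds for right triangular braidings, with all words reversed.
\end{rem}

\subsection{Proof of Theorem \ref{main}}

We embed $R$ in a pointed Hopf algebra by the reduced FRT construction, which goes back to Radford and was applied to triangular braidings by Ufer \cite{U2}. The additional point is that the resulting Hopf algebra has polynomial growth.

\begin{lem}\label{frt}
Let $V$ be left triangular. There is a finitely generated pointed Hopf algebra $H$, with $G(H)$ abelian and $\GK H<\infty$, such that $V$ is a right Yetter--Drinfeld module over $H$ with braiding $c$. Moreover, every graded braided biideal $I\subset\bigoplus_{n\ge2}V^{\otimes n}$ is a Yetter--Drinfeld submodule of $T(V)$.
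\end{lem}

\begin{proof}
Write $c(x\otimes y)=\sum c^{ab}_{xy}\,a\otimes b$, with all indices in $X$. The FRT bialgebra has generators $t_{ax}$, coproduct $\Delta t_{ax}=\sum_bt_{ab}\otimes t_{bx}$, and relations
\begin{equation}\label{rtt}
\sum_{u,v}c^{ab}_{uv}\,t_{ux}t_{vy}=\sum_{u,v}c^{uv}_{xy}\,t_{au}t_{bv}.
\end{equation}
It is coquasitriangular \cite[VIII.6]{Ka}. So $V$ is a right Yetter--Drinfeld module over it, with coaction $y\mapsto\sum_a a\otimes t_{ay}$ and action determined by $c(x\otimes y)=\sum_a a\otimes x\cdot t_{ay}$.

By triangularity, $t_{ay}$ acts as zero on $T(V)$ for $a<y$, and $g_y=t_{yy}$ multiplies each word $u$ by $\gamma_{u,y}\ne0$. Set $t_{ay}=0$ for $a<y$, adjoin inverses of the now grouplike elements $g_y$, and divide by the annihilator of $T(V)$. This annihilator is a biideal, because $T(V)\otimes T(V)$ is a sum of tensor powers of $V$. We obtain a bialgebra $H$ which acts faithfully on $T(V)$ and over which $V$ is still a Yetter--Drinfeld module. It is generated by the pointed subcoalgebra $U$ spanned by $1$, the $t_{ay}$ with $a\ge y$, and the $g_y^{-1}$. Hence $H$ is pointed, and $G(H)$ is the abelian group generated by the $g_y$. In particular $H$ is a Hopf algebra with bijective antipode.

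For $a\ge y$ and $b\ge x$, relation \eqref{rtt} reads
\[
\gamma_{b,a}\,t_{bx}t_{ay}-\gamma_{x,y}\,t_{ay}t_{bx}
=\sum_{y<u\le a}\sum_v c^{uv}_{xy}\,t_{au}t_{bv}-\sum_{y\le v<a}\sum_u c^{ab}_{uv}\,t_{ux}t_{vy}.
\]
Associate with $t_{ay}$ the interval $[y,a]\subset X$. Every term on the right has a factor whose interval is properly contained in $[y,a]$. List the generators $t_{ay}$ as $s_1,\dots,s_N$ in order of nondecreasing interval size. For $i<j$, the product $s_js_i$ is then a multiple of $s_is_j$ plus quadratic terms, each containing a generator of index less than $i$.

So reordering a word in the $s_i$ only introduces words of the same length with lexicographically larger exponent vector. By induction, every word is a combination of ordered words of the same length. Taking $a=y$ above shows that $g_y^{\pm1}$ commutes with each $s_i$ up to a nonzero scalar. Thus $\dim U^n$ grows polynomially.

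Finally let $I$ be as stated. Since $I\cap V=0$, comparing degrees gives $c(I\otimes V)\subset V\otimes I$ and $c(V\otimes I)\subset I\otimes V$. The first inclusion shows that $I$ is an $H$-submodule. The second gives $c(T\otimes I)\subset I\otimes T$. Let $r\in I$, and let $f\in T^*$ vanish on $I$. For all $v\in T$,
\[
v\cdot f(r_{(0)})r_{(1)}=(f\otimes\id)c(v\otimes r)=0.
\]
By faithfulness $f(r_{(0)})r_{(1)}=0$, so $I$ is a subcomodule.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $S_I$ is finite, Lemma \ref{count} gives $\GK R<\infty$ and (1). Conversely, assume $\GK R<\infty$. Extending the field does not change the normal words, and the Noetherian property descends. So we may assume that $k$ is algebraically closed.

The highest-degree components of the elements of $I$ span a graded braided biideal $\gr I$. Indeed, $\Delta$ and $c$ are homogeneous, and $\gr(I\otimes T+T\otimes I)=\gr I\otimes T+T\otimes\gr I$. The ideals $I$ and $\gr I$ have the same normal words. By (N1) we may therefore assume that $I$ is graded.

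We show that $R$ is Noetherian. For this purpose we may replace $V$ by $V/(I\cap V)$. That space is left triangular with respect to the normal letters, since each letter $z$ is congruent to a combination of normal letters $\ge z$. By Lemma \ref{frt} we can then form the bosonization $A=H\#R$. It is a finitely generated pointed Hopf algebra with $G(A)=G(H)$.

With $U$ as above we have $VU\subset UV$ in $A$. Hence $(U+V)^n\subset U^n(k+V)^n$, and so $\GK A<\infty$. By Proposition \ref{degen}, $A$ is Noetherian. As the antipode of $H$ is bijective, $A$ is free over $R$ on both sides. Thus $R$ is Noetherian, which is (2).

If $S_I$ were infinite, Lemma \ref{linear} would give $m(n)\ge n/C$, contrary to Lemma \ref{count}. So $S_I$ is finite.

Finally, by Theorem \ref{ufer}, a non-normal word whose proper factors are all normal is either a power $u^{h(u)}$ or a Lyndon word. In the latter case it is a letter or the product of its two Shirshov factors. This proves (3).
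\end{proof}

\subsection{A result on the relations}

In the diagonal case, Kharchenko expresses a reducible bracketed Lyndon word through PBW generators that all lie on one side of it. In the remark following his main theorem, Ufer asks whether this persists for triangular braidings. It does, with no assumption on growth. The proof is Kharchenko's argument combined with Ufer's formula for the coproduct.

Put $[x]=x$ for letters. Put $[u]=[u'][u'']-\gamma_{u'',u'}^{-1}[u''][u']$ for a Lyndon word with Shirshov decomposition $u=u'u''$, and extend multiplicatively over the Lyndon letters of a word. Let $\X_{\gg v}$ be the set of words larger than every power of the Lyndon word $v$. Equivalently, these are the words whose first Lyndon letter exceeds $v$.

By \cite[Sections 4--6]{U1}, the element $[w]$ is $w$ plus a combination of larger words of the same length, and the $[w]$ with $w\in B_I$ form a basis of $T/I$. Moreover, if $r\ge0$ and all Lyndon letters of the possibly empty word $z$ exceed $v$, then
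\begin{equation}\label{coprod}
\Delta([z][v]^r)\in\sum_{i=0}^r\binom ri_{\gamma_{v,v}}\gamma_{z,v}^i\,[v]^i\otimes[z][v]^{r-i}+k\X_{\gg v}\otimes k\X.
\end{equation}

\begin{prop}
Let $u$ be a Lyndon word. Suppose that either $u\notin S_I$ and $e=1$, or $u\in S_I$ and $e=h(u)<\infty$. Then, modulo $I$ and words shorter than $u^e$, the element $[u]^e$ is a linear combination of elements $[w]$ with $w\in B_I$, $l(w)=l(u^e)$, and all Lyndon letters of $w$ larger than $u$.
\end{prop}

\begin{proof}
We may replace $I$ by $\gr I$. In $T/I$ write $[u]^e=\sum\lambda_w[w]$ with $\lambda_w\ne0$, $w\in B_I$, $l(w)=l(u^e)$ and $w>u^e$. The first Lyndon letter of each $w$ exceeds $u$. Suppose that the smallest Lyndon letter $v$ occurring in these words satisfies $v\le u$, and let $r$ be its largest exponent.

Let $f$ be the coordinate functional of the basis element $[v]^r$. It kills $\X_{\gg v}$, because expansion in the basis replaces a word by words that are not smaller. Apply $(f\otimes\id)\Delta$ and use \eqref{coprod}. The right side becomes
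\[
\sum_{w=zv^r}\lambda_w\gamma_{z,v}^r[z].
\]
This is a nontrivial combination of basis elements whose first Lyndon letter exceeds $u$. The left side becomes zero if $v<u$, and a multiple of the basis element $[u]^{e-r}$ if $v=u$. Both cases are impossible.
\end{proof}

\section{Application to pointed Hopf algebras}\label{s:pointed}

In \cite[Section 8]{U1}, a PBW basis is obtained for Hopf algebras generated by an abelian group and a finite-dimensional stable space spanned by skew primitive elements. Under polynomial growth we need neither generation by skew primitives nor local finiteness of the action, and we obtain a finite set of PBW generators.

\begin{thm}\label{pointed}
Let $A$ be a finitely generated pointed Hopf algebra over any field, with $\GK A<\infty$. Assume that $G=G(A)$ has abelian FC-centre, as is the case if $G$ is abelian, if $G$ is torsion-free, or if $A$ is a domain. Then $A$ is Noetherian and $\GK A$ is an integer.

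If $k$ is algebraically closed, there are $s_1,\dots,s_N\in A$ and $h_1,\dots,h_N\in\{2,3,\dots,\infty\}$ such that the elements
\[
s_1^{e_1}\cdots s_N^{e_N}g\qquad(0\le e_i<h_i,\ g\in G)
\]
form a basis of $A$, and $\GK A=\GK kG+\#\{i:h_i=\infty\}$.
\end{thm}

\begin{proof}
If $A$ is a domain, then $G$ is torsion-free. Extending the field preserves pointedness, $G$ and $\GK A$, and the Noetherian property descends. So let $k$ be algebraically closed. Then $A$ is Noetherian by Proposition \ref{degen}, and we keep the notation of its proof.

By Theorem \ref{main}, $D$ has a PBW basis generated by finitely many words in $v_1,\dots,v_\theta$. The same words give a basis of $R'$. Lift the $v_i$ to homogeneous elements of $R$, and then to elements of $A$. This gives first a basis of $R$ and then the stated basis of $A$. Let $e$ be the number of infinite heights. The basis shows that $\GK A\ge e+\GK kG$.

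The reverse inequality is a variant of Zhuang's formula \cite{Zh}. Choose $M$ with $C=C_M$. Then $C^n$ is a subcoalgebra of $A_{(Mn)}$ whose set of grouplikes is $G(C)^n$. So $\gr(C^n)$ is a graded subcoalgebra of $R\#kG$ whose degree-zero part is spanned by $G(C)^n$. For an element $\sum_g r_g\#g$ of this subcoalgebra, the part of its coproduct with second factor of degree zero is $\sum_g(r_g\#g)\otimes g$. Thus only $g\in G(C)^n$ occur, and
\[
\dim C^n\le\dim R_{\le Mn}\cdot|G(C)^n|=O(n^e)\,|G(C)^n|.
\]
This proves the formula. Finally, $\GK kG$ is an integer because $G$ is finitely generated and virtually nilpotent \cite{Ba}.
\end{proof}

\section{Examples}\label{s:ex}

Two known algebras show that the hypotheses of Theorem \ref{main} cannot simply be dropped.

\begin{exmp}
Some condition on the braiding is necessary. The following braiding is of the kind studied by Gurevich \cite{Gu}. Let $V=\mathbb C^3$ and $e(x_i\otimes x_j)=\delta_{ij}\sum_lx_l\otimes x_l$. If $\lambda^2-3\lambda+1=0$, then $c=\lambda e-\id$ is a braiding. The space $\ker(\id+c)=\ker e$ generates a braided biideal, and the quotient $R$ has basis $1,x_1,x_2,x_3,x_1^2$. Since $\dim R=5$ is prime, a PBW basis would have a single generator. This is impossible, because $R^+/(R^+)^2$ has dimension three.
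\end{exmp}

\begin{exmp}
Polynomial growth cannot be weakened to subexponential growth. Consider the Lie algebra with basis $x,y_0,y_1,\dots$ and brackets $[x,y_n]=y_{n+1}$, $[y_m,y_n]=0$. Its enveloping algebra is generated by $x<y_0$, and $S_I=\{x\}\cup\{x^ny_0:n\ge0\}$ is infinite. The Hilbert series is $(1-t)^{-1}\prod_{n\ge1}(1-t^n)^{-1}$, so the growth is of type $\exp(\sqrt n)$.

Theorem \ref{main} shows that an infinite $S_I$ forces superpolynomial growth. We do not know whether it forces growth at least as fast as in this example.
\end{exmp}

\end{document}
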